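\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ray}{\mathrm{ray}}
\newcommand{\wall}{\mathrm{wall}}

\title{Global existence for capillary water waves without spatial decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
We study three-dimensional capillary water waves of infinite depth. We show that data which are small in an unweighted Sobolev space give global solutions which scatter. The proof rests on a trilinear estimate for three-wave resonances with no logarithmic loss, and on a decomposition of space-time into layers in which the high frequencies evolve perturbatively.

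\section{Introduction}

An irrotational, incompressible perfect fluid fills the region below the graph of $h(t,\cdot):\R^2\to\R$, and surface tension is the only force acting on it. Let $\psi$ be the trace of the velocity potential and $G(h)$ the Dirichlet--Neumann operator, including the factor $\sqrt{1+|\nabla h|^2}$. In suitable units,
\begin{equation}\label{ww}\tag{WW}
\p_th=G(h)\psi,\qquad
\p_t\psi=\operatorname{div}\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}-\frac{|\nabla\psi|^2}{2}+\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)}.
\end{equation}
By \cite{Z,CS}, this is the Hamiltonian system of
\[
\mathcal H=\frac12\int\psi\,G(h)\psi\,dx+\int\big(\sqrt{1+|\nabla h|^2}-1\big)\,dx .
\]
Set $\Lambda=|D|$ and $w=\Lambda h+i\Lambda^{1/2}\psi$, and write $\mathcal H=\frac12\|w\|_2^2+\cK(w)$. With $h$ taken modulo constants, \eqref{ww} becomes
\begin{equation}\label{eq}
\cL w\overset{def}{=}(\p_t+i\Lambda^{3/2})w=-i\Lambda^{3/2}\nabla\cK(w),\qquad w(0)=w_0,
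\end{equation}
where the gradient refers to the real inner product of $L^2$.

\subsection{Known results}
Germain, Masmoudi and Shatah \cite{GMS} proved global existence and scattering for \eqref{ww}. Their data remain small after twenty applications of the scaling and rotation vector fields, and satisfy an extra condition at low frequencies. For localized data in three dimensions, global solutions are also known for gravity waves \cite{GMS2,Wu}, gravity-capillary waves \cite{DIPP} and capillary waves of finite depth \cite{Wang}.

Without localization, Zheng \cite{Zheng} proved almost global existence for gravity waves. Ifrim and Tataru \cite{IT} conjectured that small Sobolev data give global solutions of \emph{cubic} quasilinear dispersive equations in two or more dimensions, and proved it for Schr\"odinger flows. Ifrim, Pineau and Tataru \cite{IPT} recently obtained global gravity waves from nonlocalized data of low regularity. Gravity waves have no nontrivial three-wave resonances, so that problem is effectively cubic. Capillary waves do have such resonances, and we know of no earlier global result for them in unweighted spaces.

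Transversal resonances between free waves are controlled by the nonlinear Loomis--Whitney inequality \cite{BCW,BHT,KS}. Trilinear transversality has also been applied to the quadratic Schr\"odinger equation in three space dimensions, where dispersion is stronger \cite{BBC}.

\subsection{Main theorem}

\begin{thm}\label{main}
Let $s\ge20$. There is $\eps_0>0$ such that, if $\|w_0\|_{H^s(\R^2)}\le\eps\le\eps_0$, then \eqref{eq} has a unique solution $w\in C(\R;H^s)$. It satisfies
\[
\|w\|_{L^\infty_tH^s}+\|w\|_{L^4_tW^{s-3,4}}\lesssim\eps,
\]
and there are $w_\pm\in H^s$ with $\|w(t)-e^{-it\Lambda^{3/2}}w_\pm\|_{H^s}\to0$ as $t\to\pm\infty$.
\end{thm}

\begin{rem}
The hypothesis says that $\nabla h_0$ and $\Lambda^{1/2}\psi_0$ are small in $H^s$. At low frequencies and at spatial infinity it asks for nothing beyond small energy. By the scaling $w(\lambda^{3/2}t,\lambda x)$, global existence and scattering hold as soon as $\|w_0\|_2^{1-1/s}\|w_0\|_{\dot H^s}^{1/s}$ is small. In particular there is no nonzero solitary wave or breather which is small in $H^s$.

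The theorem contains the existence and scattering statements of \cite{GMS}. It does not give their pointwise decay rate, which cannot hold uniformly on a ball of $H^s$. We have not tried to lower $s$.
\end{rem}

\subsection{Discussion of the difficulties and the method}

\subsubsection*{1) Resonances at every scale} The quadratic terms cannot be removed by a normal form, and without weights one cannot integrate by parts in frequency. Three resonant wave packets of any size exchange an amount of mass independent of that size. Summing the Loomis--Whitney inequality over dyadic modulations therefore loses a power of $\log t$.

\subsubsection*{2) High frequencies} The resonant effect of a wave of frequency $1$ and size $\eps$ on a wave of frequency $\lambda$ has size $\eps\lambda^{1/2}$, so it is not perturbative. We cut space-time into $O(\lambda)$ pieces on which it is. The commutators in the energy estimates gain exactly $\lambda^{-1}$, so no factor $\log\lambda$ may be lost either.

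\section{Sketch of the proof}

\subsection{Ideas of the proof}

\subsubsection*{1) Curves} The mass density of a wave is dominated by a superposition of Lipschitz curves whose velocities are close to the group velocity. On a cube, the wave differs from a slowly modulated free wave by an amount controlled by a finite measure. Our norm, a space-time variant of the $V^2$ norm of \cite{KT,HHK}, yields both facts.

\subsubsection*{2) A self-improving inequality} Given three transversal waves, we build a Whitney decomposition in which few pairs of curves share a cube, while a Kakeya sum stays bounded. The best constant $\mathcal A$ in the trilinear estimate then obeys $\mathcal A\le C+\mathcal A/2$. (For the multilinear Kakeya inequality along Lipschitz curves, with a small power loss, see \cite{G}.)

\subsubsection*{3) Layers} We cut along level sets of distribution functions of the low-frequency mass. Such functions are familiar as interaction Morawetz weights, as in \cite{IT}. The flux of a high frequency through the cuts is bounded by a positive commutator in the manner of Doi \cite{D}. The symmetry of the Hessian of $\mathcal H$ takes the place of the usual paralinearization.

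\subsection{Detailed plan of the proof}\label{plan}
Below, $\lambda,\mu\in2^{\mathbb Z}$, $u_\lambda=P_\lambda u$ are the Littlewood--Paley pieces, and $\omega(\xi)=|\xi|^{3/2}$.

\subsubsection*{The model norm} Let $L=\p_t+i\varphi(D)$, where $\varphi$ is real, supported in $|\xi|\le20$, bounded in $C^\infty$ by fixed constants, and $|\varphi|+|\nabla\varphi|\le1/10$. Let $Ef=e^{-it\varphi(D)}f$. A \emph{lens} is a set $\{\tau_-(x)<t\le\tau_+(x)\}$, where each $\tau_\pm$ is $1$-Lipschitz or infinite. Finite intersections of lenses are lenses. For a cube $q\subset\R^{1+2}$, let $d(F,q)$ be the supremum of $\|E^*(\one_\Omega F)\|_2$ over lenses $\Omega\subset q$. Define
\[
[F]_R^2=\|F\|_2^2+\sup\sum_q d(F,q)^2,\qquad \|u\|_Y=\|u\|_{L^\infty L^2}+[Lu]_\infty,
\]
where the supremum is over finite families of disjoint cubes with sides in $[1,R]$.

\subsubsection*{The space-time norm} For $\mu\le\lambda$, cover the support of $P_\lambda$ by the discs $B$ of radius $c\mu$ with centers $\xi_B\in c\mu\mathbb Z^2$. Let $p_B$ be a partition of unity made of translates of one bump, and put $T=c_1\lambda^{1/2}(c\mu)^{-2}$. The \emph{$B$-coordinates} are given by
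\[
u(t,x)=c\mu\,e^{i(x\cdot\xi_B-t\omega(\xi_B))}\,u'\big(t/T,\ c\mu(x-t\nabla\omega(\xi_B))\big).
\]
If $c_1$ is a small absolute constant, they turn $T\cL$ into an operator $L$ as above on the frequencies in $10B$. Set $\|u\|_{Y_B}=\|u'\|_Y$. Let $\Theta_{\lambda,\mu}$ be a smooth even function of $iT\cL$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. With $\Pi_B=\Theta_{\lambda,\mu}p_B(D)P_\lambda$, define
\[
\|u\|_{W_\lambda}=\|e^{it\Lambda^{3/2}}u_\lambda\|_{V^2}+\lambda^{-3/4}\|\cL u_\lambda\|_2+\sup_{\mu\le\lambda}\Big(\sum_B\|\Pi_Bu\|_{Y_B}^2\Big)^{1/2}.
\]
Here $V^2$ is the supremum norm plus the $2$-variation of an $L^2$-valued function. All these norms are invariant under space-time translations.

\subsubsection*{The energy norm} Let $\lambda\ge\lambda_0$, let $e$ be a unit vector, and use coordinates in which $e=(1,0)$. A \emph{wall} is a surface $x_1=g(t,x_2)$ with $|\p_2g|\le1$ and $|\p_tg|\le\lambda^{2/5}$. Put
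\[
\beta_g=\lambda^{3/2}\br{\lambda(x_1-g)}^{-2},\qquad \|u\|_Z=\|u\|_{L^\infty L^2}+\sup_g\|\beta_g^{1/2}u\|_2 .
\]
For $e$ in a fixed finite set, choose real even symbols $M^{\lambda,e}$, smooth at scale $\lambda$ and supported in $\{|\xi_2|\le|\xi_1|/100,\ \lambda/4\le|\xi|\le4\lambda\}$, whose sum is $1$ on the support of $P_\lambda$.

\subsubsection*{The global norm} We use the frequency envelope
\[
c_\lambda=\br\lambda^{-s}\Big(\min(\lambda,\lambda^{-1})^{1/2}+\eps^{-1}\sum_\mu\min(\lambda/\mu,\mu/\lambda)\br\mu^s\|P_\mu w_0\|_2\Big),
\]
which satisfies $c_{2\lambda}\sim c_\lambda$ and $\sum\br\lambda^{2s}c_\lambda^2\lesssim1$. Set
\[
\|w\|_X=\sup_\lambda\frac{\|w\|_{W_\lambda}}{\br\lambda c_\lambda}+\sup_{\lambda\ge\lambda_0,\,e}\frac{\|M^{\lambda,e}w\|_Z}{c_\lambda}.
\]

\subsubsection*{Two tools} A function $u$ is \emph{carried} by a positive measure $\nu$ on curves $x=\gamma(t)$ if
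\[
\int k|u|^2\,dt\,dx\le\iint k(t,\gamma(t))\,dt\,d\nu(\gamma)\qquad\text{for all }k\ge0 .
\]

\begin{prop}\label{lin}
Let $\|u\|_{W_\lambda}\le1$ in (a) and (b).
\begin{enumerate}
\item[(a)] If $p>2$ and $1/p+1/q=1/2$, then $\|u_\lambda\|_{L^pL^q}\lesssim\lambda^{1/(2p)}$. Moreover
\[
\|(1-\Theta_{\lambda,\mu})u_\lambda\|_2\lesssim\lambda^{1/4}\mu^{-1},\qquad\|\cL\Theta_{\lambda,\mu}u_\lambda\|_2\lesssim\lambda^{-1/4}\mu .
\]
\item[(b)] The function $u_\lambda$ is carried by a measure of mass $O(1)$. The velocity of each curve stays within $O(c\lambda^{1/2})$ of $\nabla\omega(\xi)$, for some $\xi$ in the spectrum of $u_\lambda$. The same holds for $\Pi_Bu$, with mass $O(\|\Pi_Bu\|_{Y_B}^2)$.
\item[(c)] For any $u$,
\[
\|u\|_{W_\lambda}\lesssim\|u_\lambda(0)\|_2+\lambda^{-3/4}\|\cL u_\lambda\|_2+\sup_{\|\cG\|_{W_\lambda}\le1}\Big|\int\br{\cL u,\cG_\lambda}\,dt\Big| .
\]
\end{enumerate}
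\end{prop}

\begin{prop}\label{ham}
For $w$ small in $H^2$, $\cK(w)=\sum_{n\ge3}\cK_n(w,\dots,w)$, with symmetric real $n$-linear forms $\cK_n$. If $f_j$ has spectrum in $|\xi|\sim\lambda_j$, then, writing $f^+=f$ and $f^-=\bar f$,
\[
\cK_n(f_1,\dots,f_n)=\sum_{\iota\in\{\pm\}^n}\iint\prod_jf_j^{\iota_j}(x+y_j)\,dx\,dm_\iota(y),
\]
where the measures $m_\iota$ depend only on the $\lambda_j$ and have mass at most $C^n$. If $\lambda_1\sim\lambda_2\sim\lambda\gg\sum_{j\ge3}\lambda_j$, we can also ensure $\int\br{\lambda(y_1-y_2)}^{20}d|m_\iota|\le C^n$.
\end{prop}

These are proved in Sections \ref{slin} and \ref{sdn}.

\subsubsection*{Control of the $X$ norm} Let $J$ be large and let $S$ be a smooth radial cutoff to $J^{-1}\lesssim|\xi|\lesssim J$. Let $\theta(t)=\theta_0(t/J^2)$, where $\theta_0$ is real, $\widehat{\theta_0}\in C_c^\infty$ and $\theta_0(0)=1$. Consider
\begin{equation}\label{trunc}
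\cL w=-i\theta\Lambda^{3/2}S\nabla\cK(Sw),\qquad w(0)=\sigma w_0,\quad 0\le\sigma\le1 .
\end{equation}

\begin{prop}\label{apriori}
If $w$ is a global solution of \eqref{trunc} and $\eps_1=\|w\|_X$ is small, then $\eps_1\lesssim\eps+\eps_1^{3/2}$, uniformly in $J$ and $\sigma$.
\end{prop}

This is proved in Section \ref{sen}, using the trilinear estimates of Section \ref{stri}. Sections \ref{slin}--\ref{slw} are independent of those two sections.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{ham} and Bernstein's inequality, $\nabla\cK$ is analytic on a small ball of $H^r$, $2\le r\le s$, with values in $H^r$. Likewise $d^2\cK$ is analytic there with values in the bounded operators on $L^2$. To see this, place the two inputs of highest frequency in $L^2$ and the others in $L^\infty$.

For fixed $J$, \eqref{trunc} is thus an ordinary differential equation for $e^{it\Lambda^{3/2}}w$ with an integrable coefficient. The set of $\sigma$ giving a small global solution is open. Only finitely many dyadic pieces evolve nonlinearly, so by Proposition \ref{lin} the norm $\|w\|_X$ is finite and continuous in $\sigma$. Proposition \ref{apriori} and continuity give, for $\sigma=1$, a global solution $w^J$ with $\|w^J\|_X\lesssim\eps$.

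Suppose $w$ and $w'$ are small in $H^s$ and solve \eqref{eq} or \eqref{trunc}. Their difference $u$ solves $\p_tu=-i\Lambda^{3/2}Au+F$, where $F$ is the difference of the truncation errors and $A=1+\int_0^1d^2\cK(w'+ru)\,dr$. The operator $A$ is symmetric and close to $1$, and $\p_tA$ is bounded on $L^2$. Hence
\[
\tfrac{d}{dt}\br{Au,u}\lesssim\|u\|_2^2+\|F\|_2^2 .
\]
This gives uniqueness. Since $\|w^J_\lambda\|_{L^\infty L^2}\lesssim\eps c_\lambda$, the truncation errors tend to $0$ in $L^2$, locally uniformly in time. So $w^J$ converges, locally uniformly in $L^2$ and then in $H^s$, to a solution $w$. The $V^2$ and $L^4$ bounds pass to the limit. Each $e^{it\Lambda^{3/2}}w_\lambda$ has finite $2$-variation, hence limits at $\pm\infty$, and the envelope gives convergence in $H^s$.
\end{proof}

\subsection{Notations}
\begin{itemize}
\item We fix $c_1$, then $c$ small, then $\lambda_0$ large, then $\eps_0$ small. A constant may depend on the parameters already fixed.
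\item $z=(t,x)$, and $\br{\cdot,\cdot}$ is the real inner product of $L^2(\R^2)$. The norm $\|\cdot\|_p$ is taken in all the variables of the function.
\item $|\nu|$ is the mass of $\nu$, and $\nu[U]$ is the mass of the curves meeting $U$.
\item Let $r\ge1$ be $1$-Lipschitz on $\R^3$ and let $c_2$ be small. A \emph{Whitney family} for $r$ is a covering by cubes $Q$ with centers $z_Q$ and sides $\ell_Q=\max(1,c_2r(z_Q))$, such that the dilates $AQ$ have overlap $O(A^3)$ for $1\le A\le1/(10c_2)$. It comes with a partition of unity $\chi_Q$, smooth at scale $\ell_Q$.
\end{itemize}

\section{Energy estimates}\label{sen}

Let $w$ be as in Proposition \ref{apriori}. We absorb the cutoffs $S$ in the forms $\cK_n$, which affects none of their properties used below. By Proposition \ref{lin}(a) and Bernstein's inequality,
\begin{equation}\label{str}
\sum_\mu\br\mu^{s-3}\big(\|w_\mu\|_4+\|w_\mu\|_\infty+\|w_\mu\|_{L^3L^\infty}+\mu^{1/2}\|w\|_{W_\mu}\big)\lesssim\eps_1 .
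\end{equation}

\subsection{Geometric notations}
Fix $\lambda\ge\lambda_0$ and $e=(1,0)$, and let
\[
\cS=\{|\xi_2|\le|\xi_1|/20,\ \lambda/16\le|\xi|\le16\lambda\}.
\]
Choose real even symbols $M_1=M^{\lambda,e},M_2,M_3,P',P$, supported in $\cS$ and smooth at scale $\lambda$. Each is to equal $1$ on a neighborhood of size $\sim\lambda$ of the support of the previous one. For $u$ with spectrum in $\cS$, let $\|u\|_W$ be the infimum of $\sum\|u^{\lambda'}\|_{W_{\lambda'}}$ over decompositions $u=\sum_{\lambda'\sim\lambda}P_{\lambda'}u^{\lambda'}$ into functions with spectrum in $\cS$.

A curve is \emph{fast} if its velocity satisfies $|v_2|\le|v_1|/10$ and $|v_1|\ge\lambda^{1/2}/10$, with $v_1$ of constant sign. Let $\|k\|_\ray$ be the supremum of $\int|k(t,\Gamma(t))|\,dt$ over fast curves $\Gamma$. Proposition \ref{lin}(b) gives
\begin{equation}\label{ray}
\int|k||u|^2\lesssim\|k\|_\ray\|u\|_W^2,\qquad\text{hence}\qquad\|u\|_Z\lesssim\|u\|_W .
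\end{equation}

A wall is \emph{flat} if $|\p_2g|\le1/10$ and $|\p_tg|\le\lambda^{1/3}$. Define $Z^\flat$ like $Z$, using only flat walls. A flat wall is a wall for every pair $(\lambda',e')$ such that the support of $M^{\lambda',e'}$ meets $\cS$. Therefore
\begin{equation}\label{nb}
\|M_jw\|_{Z^\flat}\lesssim\eps_1c_\lambda,\qquad\|M_jw\|_W\lesssim\lambda\eps_1c_\lambda .
\end{equation}
A \emph{wall operator} $\mathcal R$ is one whose kernel is $O(\beta_g(t,x)\lambda^2\br{\lambda(x-x')}^{-10})$. By Schur's test,
\begin{equation}\label{wo}
\Big|\int\br{\mathcal Ru,u'}dt\Big|\lesssim\|\beta_g^{1/2}u\|_2\|\beta_g^{1/2}u'\|_2,\qquad\|\mathcal Ru\|_2\lesssim\lambda^{3/4}\|\beta_g^{1/2}u\|_2 .
\end{equation}

A \emph{layer} is a region $\Omega=\{g_-\le x_1<g_+\}$ between two walls, possibly at infinity. Let $e_\pm=(1,\pm1/10)$. A measure $\nu$ on curves is \emph{$\eta$-thin} in $\Omega$ if, for each sign and each fast curve $\Gamma$,
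\[
\nu\{\gamma:\ (\Gamma(t)-\gamma(t))\cdot e_\pm=0\text{ for some }t\text{ with }(t,\Gamma(t))\in\Omega\}\le\eta .
\]

\subsection{The quadratic terms}
The next two propositions are proved in Section \ref{stri}.

\begin{prop}\label{glob}
For any $\lambda_1\le\lambda_2\le\lambda_3$,
\begin{multline*}
\Big|\int\theta\,\cK_3(P_{\lambda_1}u_1,P_{\lambda_2}u_2,P_{\lambda_3}u_3)\,dt\Big|\\
\lesssim\lambda_1^{1/2}\Big(\lambda_3^{-1}\|u_1\|_{W_{\lambda_1}}+\lambda_3^{-1/4}\|(1-\Theta_{\lambda_1,\lambda_1})P_{\lambda_1}u_1\|_2\Big)\|u_2\|_{W_{\lambda_2}}\|u_3\|_{W_{\lambda_3}} .
\end{multline*}
\end{prop}

\begin{prop}\label{layer}
Let $\mu\le\lambda^{1/2}$ and $b_\mu=\theta\,\Theta_{\mu,\mu}w_\mu$. Let $b$ be any of $b_\mu$, $\mu^{-1}\p_xb_\mu$, $\mu^{-3/2}\p_tb_\mu$. There is a measure $\nu_\mu$ on curves of speed $O(\mu^{1/2})$, with $|\nu_\mu|\lesssim\|w\|_{W_\mu}^2$, with the following properties. Its density $\rho_\mu(t,\cdot)$ at time $t$ satisfies
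\[
|b|^2\lesssim\rho_\mu\lesssim\mu^2|\nu_\mu|,\qquad\rho_\mu(t,x)\lesssim\br{\mu(x-x')}^{10}\rho_\mu(t,x').
\]
If $\nu_\mu$ is $\eta$-thin in a layer $\Omega$, then $\|\one_\Omega\rho_\mu\|_\ray\lesssim\mu\eta\lambda^{-1/2}$ and
\[
\Big|\int\cK_3(b,u,P'\one_\Omega u')\,dt\Big|\lesssim(\mu\eta)^{1/2}\lambda^{-1}\|u\|_W\|u'\|_W .
\]
\end{prop}

We also use that, for $\cK_3$, the measures in Proposition \ref{ham} gain a factor $(\lambda_{\min}/\lambda_{\max})^{1/2}$; see \eqref{symb}.

\subsection{Low frequencies}
In this subsection only, $\lambda<\lambda_0$. We apply Proposition \ref{lin}(c). By \eqref{str}, $P_\mu\nabla\cK(w)$ is $O(\eps_1^2)$ in $L^2$ for every $\mu$, and its terms of degree at least three are $O(\eps_1^3)$ in $L^{4/3}$. The first bound also gives $\|(1-\Theta_{\mu,\mu})w_\mu\|_2\lesssim\eps_1^2$.

For the quadratic terms we use Proposition \ref{glob}. When the lowest frequency belongs to $w$, they contribute $\lambda^{3/2}\sum_{\mu\le\lambda}\mu^{1/2}\lambda^{-1}\eps_1^2$. When it belongs to the test function, they contribute $\lambda^{5/4}\sum_{\mu\ge\lambda}\mu^{-1/4}\eps_1^2$. Both are $O(\lambda\eps_1^2)$, and so
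\begin{equation}\label{low}
\|w\|_{W_\lambda}\lesssim\eps c_\lambda+\lambda^{3/4}\eps_1^2\lesssim(\eps+\eps_1^2)c_\lambda\qquad(\lambda<\lambda_0).
\end{equation}

\subsection{Rewriting the equation at high frequencies}
Let $w_{lo}=\sum_{\mu\le\lambda^{1/2}}w_\mu$. The equation gives
\[
(1-\Theta_{\mu,\mu})w_\mu=k_\mu*\theta P_\mu\nabla\cK(w),
\]
where $k_\mu$, $\mu^{-1}\p_xk_\mu$ and $\mu^{-3/2}\p_tk_\mu$ are space-time measures of mass $O(1)$. Split this function as $q_\mu+r_\mu$, with $q_\mu=k_\mu*\theta P_\mu\nabla\cK(w_{lo})$. Define symmetric real-linear operators $H=H_1+H_2$ by
\begin{align*}
\br{H_1u,u'}&=6\sum_{\mu\le\lambda^{1/2}}\cK_3(b_\mu,P'u,P'u'),\\
\br{H_2u,u'}&=6\theta\sum_{\mu\le\lambda^{1/2}}\cK_3(q_\mu,P'u,P'u')+\theta\sum_{4\le n\le\lambda^{1/4}}n(n-1)\cK_n(w_{lo},\dots,w_{lo},P'u,P'u').
\end{align*}
For $j=1,2$, put $v=M_jw$ and $\tilde v=M_{j+1}w$. From now on $\omega$ also denotes a smooth truncation of $\Lambda^{3/2}$ to $|\xi|\sim\lambda$. Then
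\[
\cL v=-i\omega Hv-i\omega[M_j,H]\tilde v+F_0 .
\]
The remainder $F_0$ collects the terms with two inputs of frequency above $\lambda^{1/2}$, those containing $r_\mu$, and those with $n>\lambda^{1/4}$. Terms of the last kind carry a factor $(C\eps_1)^{n-1}$. The others have an input of frequency $\gtrsim\lambda/n$ and a second one above $\lambda^{1/2}$, so they gain $(\lambda/n)^{3-s}\lambda^{(3-s)/2}$ by \eqref{str}. Estimate $F_0$ in $L^2$ by H\"older's inequality. In the duality term of Proposition \ref{lin}(c), use Proposition \ref{glob} for its quadratic part and $L^{4/3}$ for the rest. Since $s\ge20$, the solution of $\cL v^1=F_0$, $v^1(0)=0$, satisfies
\begin{equation}\label{v1}
\sum_{\lambda'\sim\lambda}\|v^1\|_{W_{\lambda'}}\lesssim\lambda^{-1}\eps_1^2c_\lambda .
\end{equation}
The main part $v^0=v-v^1$ solves
\begin{equation}\label{v0}
\p_tv^0=-i\omega(1+H)v^0+F,\qquad F=-i\omega[M_j,H]\tilde v-i\omega Hv^1 .
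\end{equation}

\subsection{The layers}
Given a partition of space-time into layers $\Omega_k$, call an operator $\cT=P\cT P$ \emph{perturbative} if:
\begin{enumerate}
\item[(i)] its kernel is bounded by $\kappa(t,x)\lambda^2\br{\lambda(x-x')}^{-20}$, where $\kappa\lesssim\eps_1$ and $\|\one_{\Omega_k}\kappa^2\|_\ray\lesssim\eps_1^2\lambda^{-3/2}$ for all $k$;
\item[(ii)] $|\int\br{\cT u,\one_\Omega u'}dt|\lesssim\eps_1\lambda^{-3/2}\|u\|_W\|u'\|_W$ for every layer $\Omega$ contained in some $\Omega_k$.
\end{enumerate}

\begin{lem}\label{cut}
There is a partition into $O(\lambda)$ layers with flat walls for which $H$ and $[\p_x,H]$ are perturbative. So is $\p_tH$, up to an operator whose norm on $L^2$ is $O(\eps_1)$ in $L^1_t$.
\end{lem}

\begin{proof}
Let $\|\kappa\|_\wall$ be the infimum of the masses of the positive measures $m$ on flat walls such that $|\kappa|\le\int\beta_g\,dm(g)$. This norm is translation invariant, and $\|ff'\|_\wall^2\le\|f^2\|_\wall\|f'^2\|_\wall$. Let $\mu\le\lambda^{1/2}$ and let $\nu$ carry $w_\mu$. Since $w_\mu$ is frequency localized,
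\[
|w_\mu|^2\lesssim\int\mu^2\br{\mu(x_1-\gamma_1(t))}^{-2}d\nu(\gamma),\qquad\text{so}\qquad\|w_\mu^2\|_\wall\lesssim\mu\lambda^{-1/2}\|w\|_{W_\mu}^2 .
\]
Every coefficient of $H_2$ is an average of products of at least two such factors. By Proposition \ref{ham} and \eqref{str}, $H_2$ and $[\p_x,H_2]$ obey the kernel bound in (i) with a function $\kappa_2$ such that
\[
\kappa_2\lesssim\eps_1^2,\qquad\kappa_2\le\int\beta_g\,dm,\qquad|m|\lesssim\eps_1^2\lambda^{-1/2}.
\]
The same holds for $\p_tH_2$, except for the terms containing $\theta'$, and those with $n\ge4$ containing $\cL w_{lo}$. These are integrable in time, since $\cL w_\mu\in L^{3/2}L^\infty$ and $w_\mu\in L^3L^\infty$ with summable norms.

Put $\vartheta_\mu=\min(\mu,\mu^{-1})^{1/2}$ and, omitting measures which vanish,
\[
a(t,x)=\sum_{\mu\le\lambda^{1/2},\,\pm}\frac{\vartheta_\mu}{|\nu_\mu|}\,\nu_\mu\{\gamma:(x-\gamma(t))\cdot e_\pm\ge0\}+\frac1{|m|}\int\arctan\lambda(x_1-g)\,dm(g).
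\]
This function is bounded, and each of its terms is nondecreasing in all directions with $x_1\ge|x_2|/10+\lambda^{1/3}|t|$. So the sets $\Omega_k=\{k\le\lambda a<k+1\}$ are $O(\lambda)$ layers with flat walls.

Along a fast curve in $\Omega_k$, each term varies by at most $1/\lambda$. Hence $\|\one_{\Omega_k}\kappa_2\|_\ray\lesssim|m|/\lambda$, which by \eqref{ray} settles $H_2$. For the same reason $\nu_\mu$ is $\eta_\mu$-thin in $\Omega_k$, with $\eta_\mu=|\nu_\mu|/(\lambda\vartheta_\mu)$. We have $\sum\br\mu^{3/2}(\mu\eta_\mu)^{1/2}\lesssim\eps_1\lambda^{-1/2}$. Proposition \ref{layer} now settles $H_1$ and its derivatives, with $\kappa\sim\sum\br\mu^{3/2}(\mu\rho_\mu/\lambda)^{1/2}$.
\end{proof}

Composing a perturbative operator with a translation by $y$ keeps it perturbative, with constants polynomial in $\lambda|y|$. Indeed, moving a cutoff $\one_\Omega$ produces $\eps_1\lambda^{-3/2}$ times a wall operator. The class is therefore stable under multipliers which are smooth at scale $\lambda$. If such a multiplier $M$ has a real kernel $\check M$, then
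\[
[M,H]=-\int\!\!\int_0^1\check M(y)\,e^{-ry\cdot\nabla}[y\cdot\nabla,H]\,e^{-(1-r)y\cdot\nabla}\,dr\,dy ,
\]
so $\lambda[M,H]$ is perturbative. Thus
\begin{equation}\label{F}
F=\lambda^{1/2}\big(\cT\tilde v+\cT'(\lambda v^1)\big),\qquad\cT,\cT'\text{ perturbative}.
\end{equation}

Let $\chi_k$ be $\one_{\Omega_k}$ mollified in $x$ at scale $1/\lambda$, and define
\[
\tn u=\inf_{u=u^\flat+u^\sharp}\Big(\|u^\flat\|_{Z^\flat}+\sup_k\|P\chi_ku^\flat\|_W+\|u^\sharp\|_W\Big).
\]
For perturbative $\cT$ we have
\begin{equation}\label{sum}
\Big|\int\br{\cT u,u'}dt\Big|\lesssim\eps_1\lambda^{-1/2}\tn u\,\tn{u'},\qquad\|\cT u\|_2\lesssim\eps_1\lambda^{-1/4}\tn u .
\end{equation}
To see this, write $\cT=\sum_k\one_{\Omega_k}\cT$. In $P\one_{\Omega_k}\cT$ we may insert $\chi_k$ on either side, and in $\one_{\Omega_k}\cT$ on the right. The error is $\eps_1\lambda^{-3/2}$ times wall operators with flat walls. Apply (i), (ii) and \eqref{wo} on each layer, and sum over the $O(\lambda)$ layers.

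Given a wall $g$, mollify it in $x_2$ at scale $A/\lambda$ and put $\alpha=\arctan(\lambda(x_1-g)/A)$. Here $A$ is a large absolute constant.

\begin{lem}\label{one}
For all $k$ and $\lambda'\sim\lambda$, $\|P\chi_kv^0\|_{W_{\lambda'}}\lesssim\|v^0\|_{Z^\flat}+\eps_1^2c_\lambda$. The same bound holds for $P\chi_k\alpha v^0$, with $Z$ in place of $Z^\flat$.
\end{lem}

\begin{proof}
Let $\chi=\chi_k\alpha$; for the first claim, replace $\alpha$ by $1$. By \eqref{v0},
\[
\cL P\chi v^0=-iP\one_{\Omega_k}\omega H(P\chi v^0)+P\one_{\Omega_k}\alpha F+P(\chi_k-\one_{\Omega_k})\alpha F+P\mathcal Rv^0 .
\]
Here $\mathcal R=\p_t\chi+i[\omega,\chi]-i(\chi\omega H-\one_{\Omega_k}\omega H\chi)$ is a sum of wall operators, for $g$ and the two walls of $\Omega_k$.

Apply Proposition \ref{lin}(c). By (i) and (ii), the first term contributes $O(\eps_1)\|P\chi v^0\|_W$. This is finite because $\theta$ is integrable, so it can be absorbed. The function $\one_{\Omega_k}\alpha$ is an integral, of bounded total mass, of indicators of layers contained in $\Omega_k$. So by \eqref{F}, \eqref{nb} and \eqref{v1}, the second term contributes
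\[
\eps_1\lambda^{-1}(\|\tilde v\|_W+\lambda\|v^1\|_W)\lesssim\eps_1^2c_\lambda .
\]
The last two terms are covered by \eqref{wo}.
\end{proof}

\subsection{Energy and flux}
Lemma \ref{one} with $j=2$ gives $\tn{M_2w}\lesssim\eps_1c_\lambda$. Now take $j=1$. Then $\tilde v$, $\lambda v^1$, $v^0$ and $\alpha v^0$ all have $\tn\cdot$ norm $O(\eps_1c_\lambda)$.

Since $H$ is symmetric,
\[
\tfrac d{dt}\br{(1+H)v^0,v^0}=\br{\p_tHv^0,v^0}+2\br{F,v^0}+2\br{F,Hv^0}.
\]
By Lemma \ref{cut}, \eqref{F} and \eqref{sum}, the integral over $\R$ of each term on the right is $O(\eps_1^3c_\lambda^2)$. We need this on $[0,t_0]$. Let $\zeta(t)$ be $\one_{[0,t_0]}$ mollified at scale $\lambda^{-3/2}$. Replacing the sharp cutoff by $\zeta$ costs $O(\eps_1^3c_\lambda^2)$, by the $L^\infty L^2$ bounds. Lemma \ref{one} also holds for $\zeta v^0$. Indeed, $\zeta'v^0$ is bounded in $L^1L^2$ and in $\lambda^{3/4}L^2$, and $\zeta$ can be moved onto the test functions, by Lemma \ref{time} below. The same argument applies to $\zeta\alpha v^0$. Hence
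\begin{equation}\label{en}
\|v^0\|_{L^\infty L^2}^2\lesssim(\eps^2+\eps_1^3)c_\lambda^2 .
\end{equation}

For the flux, let $\varsigma$ be a real odd symbol, smooth at scale $\lambda$ and equal to $\operatorname{sign}\xi_1$ on $\cS$. Split $v^0=v_++v_-$ according to this sign, and put
\[
I=\br{\alpha v^0,\varsigma v^0}=\sum_\pm\pm\br{\alpha v_\pm,v_\pm}.
\]
Then
\begin{equation}\label{mor}
\frac{dI}{dt}=\sum_\pm\pm\br{(\p_t\alpha+i[\omega,\alpha])v_\pm,v_\pm}+\br{F-i\omega Hv^0,(\alpha\varsigma+\varsigma\alpha)v^0}.
\end{equation}
Let $\varpi^2=\p_1\alpha$. Both $\varpi$ and $\p_2g$ vary at scale $A/\lambda$, and $|\p_t\alpha|\le\lambda^{2/5}\varpi^2$. Expanding the commutator to first order, the sum in \eqref{mor} equals
\[
\sum_\pm\pm\br{(\p_1\omega(D)-\p_2g\,\p_2\omega(D))\varpi v_\pm,\varpi v_\pm}+O(A^{-1}\lambda^{1/2}+\lambda^{2/5})\sum_\pm\|\varpi v_\pm\|_{L^2_x}^2 .
\]
Near the spectrum of $v_\pm$ we have $\pm\p_1\omega\ge\lambda^{1/2}/2$ and $|\p_2\omega|\le\lambda^{1/2}/4$. We may modify the symbols elsewhere so that these bounds hold globally, with an error of the same form. For $A$ and $\lambda_0$ large, the sum is therefore $\gtrsim\int\beta_g|v^0|^2dx$.

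For the other terms let $N=i\omega\varsigma$, which is skew and has a real kernel. Modulo $\eps_1$ times wall operators, $\alpha$ commutes with every factor in the term containing $H$. That term thus equals $2\br{Hv^0,\alpha Nv^0}$, and then $\br{[H,N]v^0,\alpha v^0}$, by the symmetry of $H$. The operator $\lambda^{-1/2}[H,N]$ is perturbative. The term containing $F$ is $2\br{\varsigma F,\alpha v^0}+\br{F,[\alpha,\varsigma]v^0}$, and $\lambda^{3/2}[\alpha,\varsigma]$ is a wall operator. By \eqref{wo} and \eqref{sum}, all these terms have time integral $O(\eps_1^3c_\lambda^2)$.

Since $I$ is bounded by \eqref{en}, we obtain $\|v^0\|_Z\lesssim(\eps+\eps_1^{3/2})c_\lambda$. Summing Lemma \ref{one} over the layers gives $\|v^0\|_{W_\lambda}\lesssim\lambda(\eps+\eps_1^{3/2})c_\lambda$. Together with \eqref{v1} and \eqref{low}, this proves Proposition \ref{apriori}.

\section{Trilinear estimates}\label{stri}

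This section rests on the following theorem, proved in Section \ref{slw}. Here $\mathbf e_1,\mathbf e_2,\mathbf e_3$ is the standard basis of $\R^3$, and each $u_j$ has its own symbol $\varphi_j$. The class of symbols is stable under complex conjugation of $u_j$.

\begin{thm}\label{LW}
There is an absolute $\delta>0$ with the following property. Let $A_1,A_2,A_3$ be invertible linear maps of $\R^3$ with $A_j(1,0)=\mathbf e_j$ and $|A_j(0,x)|\le\delta|x|$. Put $U_j=|\det A_j|^{-1/2}u_j\circ A_j^{-1}$. If $\chi$ is supported in a cube of side $R\ge1$, with $|\p^\alpha\chi|\le R^{-|\alpha|}$ for $|\alpha|\le4$, then
\[
\Big|\int\chi\,e^{i\sigma\cdot z}\,U_1U_2U_3\,dz\Big|\lesssim\prod_j\|u_j\|_Y ,
\]
uniformly in $R$, in $\sigma\in\R^3$ and in the $A_j$.
\end{thm}

\subsection{Examination of the symbols and the phases}

\subsubsection{The symbols} The classical expansion of $G(h)$ \cite{CS} gives
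\[
\cK_3(w,w,w)=\frac12\int h\big(|\nabla\psi|^2-(\Lambda\psi)^2\big)\,dx .
\]
Consider one input of frequency $|\xi_1|\sim1$, and inputs $u_2^{\iota_2},u_3^{\iota_3}$, where $u_j$ has frequency $\xi_j$ and $r_j=|\xi_j|\sim\lambda\gg1$. The symbol can be written in the two forms
\begin{equation}\label{symb}
\lambda^{-1}\big(m_0+(\iota_2\omega(\xi_2)+\iota_3\omega(\xi_3))\,m_1\big)=\lambda^{-1/2}m_2,
\end{equation}
where the $m_i$ are bounded, and smooth at scale $1$ in $\xi_1$ and at scale $\lambda$ in $\xi_2$.

Indeed, if the low frequency falls on $h$, the symbol is $O(\lambda^{-1})$, because the numerator is a multiple of $(r_2-r_3)^2-|\xi_1|^2$. If it falls on $\psi$, the symbol is $O(\lambda^{-1/2})$, which suffices when $\iota_2=\iota_3$. When $\iota_2=-\iota_3$, it is a constant times
\[
\frac{(r_3^{3/2}-r_2^{3/2})|\xi_1|-\frac12(r_2^{1/2}+r_3^{1/2})(r_3^2-r_2^2)-\frac12(r_3^{1/2}-r_2^{1/2})|\xi_1|^2}{|\xi_1|^{1/2}\,r_2r_3}.
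\]
This is $r_3^{3/2}-r_2^{3/2}$ times a symbol of size $\lambda^{-1}$.

\subsubsection{The phases} Take three discs $B_j$ of radius $c\mu$, at frequencies $\mu=\lambda_1\le\lambda_2\sim\lambda_3\sim\lambda$, with signs $\iota_j$. Call them \emph{resonant} if there are $\xi_j\in2B_j$ with $\sum\iota_j\xi_j=0$ and $|\sum\iota_j\omega(\xi_j)|\le c\mu^{3/2}$. After relabeling, $\xi_3=\xi_1+\xi_2$ and $\mu\sim|\xi_1|\le|\xi_2|\le|\xi_3|$. For collinear frequencies, the quotient
\[
\frac{\omega(\xi_3)-\omega(\xi_1)-\omega(\xi_2)}{|\xi_1||\xi_2|^{1/2}}
\]
stays away from $0$, and it extends continuously to $|\xi_1|/|\xi_2|=0$. So for $c$ small, $|\det(\xi_1,\xi_2)|\sim\mu\lambda$. With $v_j=\nabla\omega(\xi_j)$, a computation gives
\[
\det(v_2-v_1,v_3-v_1)=\frac94\det(\xi_1,\xi_2)\,\frac{|\xi_3|^{1/2}-|\xi_1|^{1/2}-|\xi_2|^{1/2}}{(|\xi_1||\xi_2||\xi_3|)^{1/2}} .
\]
The triangle $v_1v_2v_3$ therefore has area $\sim\mu$, while $|v_2-v_3|\lesssim\mu\lambda^{-1/2}$ and $|v_j|\lesssim\lambda^{1/2}$. This remains true at the centers of the discs, which we use from now on.

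Let $T_j$ be the time scale of $B_j$. The \emph{adapted coordinates} are those of the basis $T_j(1,v_j)$. By Cramer's rule, a spatial vector of length $(c\mu)^{-1}$ has adapted coordinates $O(c)$. So for $c$ small, the maps $A_j$ from $B_j$-coordinates to adapted coordinates are as in Theorem \ref{LW}. The basis has determinant $\sim T_1T_2T_3\mu$. Letting $R\to\infty$ we get, for resonant discs and an integrable product,
\begin{equation}\label{res}
\Big|\int u_1^{\iota_1}u_2^{\iota_2}u_3^{\iota_3}\,dt\,dx\Big|\lesssim\mu^{-1/2}\prod_j\|u_j\|_{Y_{B_j}} .
\end{equation}

\subsection{Proof of Propositions \ref{glob} and \ref{layer}}
Rescale the lowest frequency to $1$, and keep the name $\lambda$ for the high frequency. In Proposition \ref{layer} we then have $\lambda\ge\lambda_0^{1/2}$, and walls have speed at most $\lambda_0^{-1/10}\lambda^{1/2}$. Call the two high-frequency dyadic pieces $u_2,u_3$, and normalize their $W_{\lambda_j}$ norms to $1$. We omit conjugation signs.

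In Proposition \ref{glob}, the contribution of $(1-\Theta_{1,1})P_1u_1$ is bounded in $L^2\times L^4\times L^4$. We are left with $b=\theta\Theta_{1,1}P_1u_1$. If $\lambda\lesssim1$, the same bound lets us insert $\Theta_{\lambda_j,1}$ on the other inputs. Then only resonant discs contribute, and \eqref{res} concludes. For $\lambda\gg1$ we treat both propositions together. In the first, $\Omega=\R^3$, $\eta=|\nu|$, and $\|\cdot\|_\ray$ includes fast curves in every direction.

\emph{Step 1: the measure.} By Lemma \ref{mult}, the $O(1)$ pieces $p_B(D)b$ are bounded in $Y_B$. So are their derivatives, since their space-time spectrum is bounded. Let $\nu$ be the sum of the tempered measures (Section \ref{curves}) of these pieces and of their derivatives of order at most two. In Proposition \ref{layer} we do this once, for $b_\mu$. The density $\rho$ satisfies $\rho(z)\lesssim\br{z-z'}^{10}\rho(z')$ and $|b|^2+|\p_tb|^2\lesssim\rho\lesssim|\nu|$.

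Along a fast curve, $\nu\{(x-\gamma(t))\cdot e_+\ge0\}$ varies monotonically at a rate $\gtrsim\lambda^{1/2}\rho$. Hence $\|\one_\Omega\rho\|_\ray\lesssim\eta\lambda^{-1/2}$. Let $\Omega(\ell)$ be the part of $\Omega$ within $x_1$-distance $O(\ell)$ of its walls. By the Cauchy--Schwarz inequality,
\begin{equation}\label{zone}
\|\one_{\Omega(\ell)}\rho^{1/2}\|_\ray\lesssim(\ell\eta/\lambda)^{1/2}.
\end{equation}
Define $\zeta_\ell$ by moving both walls inward by $C\ell$, and mollifying the indicator at scale $\ell$ in $x$ and $\ell\lambda^{-1/2}$ in $t$. Then $0\le\zeta_\ell\le\one_\Omega$, with equality outside $\Omega(\ell)$.

\emph{Step 2: moving the cutoff.} The form is an integral of products $b(x)u_2(x+y)(\one_\Omega u_3)(x+y')$, against a rapidly decreasing kernel of mass $O(\lambda^{-1/2})$. The difference $\one_\Omega(x+y')-\zeta_1(x)$ vanishes unless $x$ or $x+y'$ lies in $\Omega(\br{y'})$. By \eqref{ray} and \eqref{zone}, with an error $O(\eta^{1/2}\lambda^{-1})$ we may drop $\one_\Omega$ and replace $b$ by $\tilde P(\zeta_1b)$. Here $\tilde P$ is a fattened projection to frequency $1$.

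\emph{Step 3: the symbol.} Write $\Theta_\mu$ for $\Theta_{\lambda_j,\mu}$. If $k$ has spatial frequency $O(1)$ and $\mu\ge1$, Proposition \ref{lin}(b) and the orthogonality of the discs give
\begin{equation}\label{bil}
\|k\,\Theta_\mu u_j\|_2^2\lesssim\|k^2\|_\ray,\qquad\Big|\int k\,\Theta_\mu u_2\,\Theta_\mu u_3\Big|\lesssim\|k\|_\ray .
\end{equation}
Both bounds also hold without $\Theta_\mu$. Take $\mu\sim\lambda^{1/2}$. By Proposition \ref{lin}(a), inserting $\Theta_\mu$ on $u_2$ and $u_3$ costs
\[
\lambda^{-1/2}\cdot\lambda^{-1/4}\cdot(\eta\lambda^{-1/2})^{1/2}=\eta^{1/2}\lambda^{-1}.
\]
Now use the first form of \eqref{symb}, write $i\omega(D)=\cL-\p_t$, and integrate by parts in time. The terms with $\cL\Theta_\mu u_j$ cost $\lambda^{-1}\lambda^{1/4}(\eta\lambda^{-1/2})^{1/2}$. The term with $\p_t\zeta_1$ costs $\lambda^{-1}\lambda^{1/2}(\eta/\lambda)^{1/2}$. Both equal $\eta^{1/2}\lambda^{-1}$.

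The symbols $m_0,m_1$ have integrable kernels. By translation invariance it remains to prove, for $b'=b$ or $\p_tb$, that
\[
\Big|\int\tilde P(\zeta_1b')\,\Theta_\mu u_2\,\Theta_\mu u_3\Big|\lesssim\eta^{1/2}.
\]

\emph{Step 4: reduction to resonant discs.} Replacing $\Theta_\mu$ by $\Theta_1$ costs $\lambda^{1/4}(\eta\lambda^{-1/2})^{1/2}=\eta^{1/2}$. Replacing $\zeta_1$ by $\zeta=\zeta_{C_3\lambda}$, with $C_3$ a large constant, costs $O(\eta^{1/2})$ by \eqref{zone}.

Let $u_1=p_{B_1}(D)b'$. Let $\tilde\Pi$ be a space-time multiplier equal to $1$ on the spectrum of $u_1$, and supported in $\{|\xi'|\le2,\ |\tau'|\le10\}$ in $B_1$-coordinates. The functions $\tilde P(\zeta u_1)$, $\tilde\Pi(\zeta u_1)$ and $\zeta u_1$ differ by commutators, whose ray norm is $O(\eta^{1/2})$ by \eqref{zone}. With $\tilde\Pi(\zeta u_1)$, only resonant triples contribute, and each $B_2$ or $B_3$ occurs in $O(1)$ of them. On these triples we return to $\zeta u_1$.

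Summing over the discs by the Cauchy--Schwarz inequality, Proposition \ref{glob} follows from \eqref{res}, and Proposition \ref{layer} from the next lemma. \qed

\subsection{Resonant interactions in a layer}

\begin{lem}
For resonant discs, $|\int\zeta u_1u_2u_3|\lesssim\eta^{1/2}\|u_2\|_{Y_{B_2}}\|u_3\|_{Y_{B_3}}$.
\end{lem}

\begin{proof}
\emph{Step 1: the cubes.} Normalize both norms to $1$. By Lemma \ref{mult}, $\zeta u_2$ is bounded in $Y_{B_2}$. Let $\nu_2,\nu_3$ be the tempered measures of $\zeta u_2$ and $u_3$; their curves are fast. Let $n=v_2/|v_2|$. Up to a linear map which is bounded with bounded inverse, the adapted coordinates are
\[
\mathsf x=\lambda^{-1}x\cdot n,\qquad\mathsf y=x\cdot n^\perp,\qquad\mathsf s=t-x\cdot n/|v_2| .
\]
Distances and cubes refer to the adapted coordinates, unless they are called Euclidean. Adapted distance is $\lesssim$ Euclidean distance. Each wall is a graph of $\mathsf x$ over $(\mathsf y,\mathsf s)$ with slope $O(\lambda^{-1/2})$. Along the curves of $\nu_2$ and $\nu_3$, $|d\mathsf s/d\mathsf x|\lesssim\lambda^{-1/2}$.

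Call a ball of radius $r'\ge1$, centered at a point $z'$ of a wall, \emph{heavy} if the curves passing within Euclidean distance $r'$ of its intersection with $\Omega$ have $\nu$-mass greater than $10\eta$. We may assume $\Omega\ne\emptyset$. If there is no heavy ball, then $|\nu|\le10\eta$ and \eqref{res} suffices. Otherwise let $r(z)=\inf(r'+|z-z'|)$, over heavy balls, and take a Whitney family for $r$. We fix a large constant $C_2$, then $c_2\ll1/C_2$, then $C_3\gg C_2$.

Let $m_1(Q)=\nu[C_0Q]$ and $m_j(Q)=\nu_j[C_0Q]$, with $C_0$ a fixed dilation factor. By Theorem \ref{LW} and Lemma \ref{loc}, the cube $Q$ contributes $O((m_1m_2m_3)^{1/2}(Q))$. Only cubes meeting the support of $\zeta$ matter. Let $d_Q$ be the distance from $z_Q$ to the walls. Then $d_Q\le r(z_Q)\le\ell_Q/c_2$.

\emph{Step 2: cubes with $d_Q\le C_2\ell_Q$.} Since $C_3\gg C_2$, these have $\ell_Q=c_2r(z_Q)$. The ball of radius $r(z_Q)/2$ around the nearest point of a wall is then not heavy. Cut $u_1$ off to the Euclidean $\ell_Q$-neighborhood of $Q\cap\Omega$. Lemma \ref{loc} lets us replace $m_1(Q)$ by $O(\eta)$. A curve of $\nu_2$ or $\nu_3$ meets $O(1)$ of these cubes $C_0Q$, since each is within $O(C_2\ell_Q)$ of a point where the curve crosses a wall. Their total contribution is $\lesssim\eta^{1/2}\sum(m_2+m_3)\lesssim\eta^{1/2}$.

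\emph{Step 3: the other cubes.} Suppose a curve $\gamma$ of $\nu$ and a curve $\Gamma$ of $\nu_j$ both meet $C_0Q$. Then they come within Euclidean distance $O(\ell_Q)$ of each other. So $(\Gamma-\gamma)\cdot e_+$ vanishes at a point of $\Gamma$ in a fixed dilate of $Q$, which lies in $\Omega$. Thinness and bounded overlap give $\sum m_1m_j\lesssim\eta$ for $j=2,3$.

The \emph{foot} of a curve meeting $C_0Q$ is its intersection with the wall nearest to $Q$. Call $Q$ \emph{$j$-good} if $r\ge\ell_Q$ at the foot of every curve of $\nu_j$ meeting $C_0Q$. In that case $\ell_Q$ is comparable to the value of $r$ at the foot, and $Q$ is within $O(\ell_Q)$ of it. So each such curve meets $O(1)$ $j$-good cubes, and
\[
\sum_{3\text{-good}}(m_1m_2m_3)^{1/2}\le\Big(\sum m_1m_2\Big)^{1/2}\Big(\sum_{3\text{-good}}m_3\Big)^{1/2}\lesssim\eta^{1/2}.
\]
The same holds for $2$-good cubes.

\emph{Step 4: each of these cubes is $2$-good or $3$-good.} Otherwise, for $j=2,3$, there is a foot $z_j$ and a set $\cG_j$ of curves with $\nu(\cG_j)>10\eta$, with the following property. Each $\gamma\in\cG_j$ passes within Euclidean distance $\ell_Q$ of a point $(t_\gamma,x_\gamma)\in\Omega$ which is within $\ell_Q$ of $z_j$.

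The two feet are reached from $C_0Q$ in directions close to $\mathbf e_2$ and $\mathbf e_3$, so $|z_2-z_3|\gtrsim d_Q$. Their $\mathsf x$ and $\mathsf s$ coordinates differ by $O(\ell_Q+\lambda^{-1/2}d_Q)$. Hence their $\mathsf y$ coordinates differ by $\gtrsim d_Q$. For $\gamma\in\cG_2$ and $\gamma'\in\cG_3$ put $\Delta=x_\gamma-x_{\gamma'}$. Then $|\Delta|\gtrsim d_Q$ and $|t_\gamma-t_{\gamma'}|\lesssim\ell_Q+\lambda^{-1/2}|\Delta|$, so that
\[
x_\gamma-\gamma'(t_\gamma)=\Delta+O(C_2^{-1}+\lambda^{-1/2})|\Delta| .
\]

Suppose the wall is $g_-$; the other case is symmetric. The segment from $(t_\gamma,x_\gamma)$ to $z_Q$ is fast, so it lies in $\Omega$. At $z_Q$ both numbers $(x-\gamma'(t))\cdot e_\pm$ are positive, of size $\lambda d_Q$. By thinness, for each $\gamma$, both are still nonnegative at $(t_\gamma,x_\gamma)$, except for a mass $2\eta$ of curves $\gamma'$. When both are nonnegative, the last display forces $\Delta_1>0$. Thus $\Delta_1>0$ for at least $4/5$ of the pairs $(\gamma,\gamma')$. Exchanging $\cG_2$ and $\cG_3$, we find $\Delta_1<0$ for at least $4/5$ of them. This is a contradiction.
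\end{proof}

\section{Estimates for the linear group}\label{slin}

\subsection{Traces and curves}\label{curves}
We work with the model operator $L$. By nonstationary phase, the kernel $K(t,x)$ of $e^{-it\varphi(D)}-1$ satisfies
\begin{equation}\label{ker}
|K(z)|\lesssim_N\br z^{-N}\qquad\text{if }|x|\ge|t|/8 .
\end{equation}

\begin{lem}\label{meas}
Let $\|u\|_Y\le1$ and $F=Lu$.
\begin{enumerate}
\item[(a)] $u$ is carried by a measure $\nu$ of mass $O(1)$ on curves of speed at most $1$. If $F=0$, the speed can be taken at most $1/4$.
\item[(b)] There is a measure $\pi$ of mass $O(1)$ on $\R^3$ such that $\|F\|_{L^2(Q)}^2+\sum d(F,q)^2\le\pi(CQ)$, for every cube $Q$ and all disjoint cubes $q\subset Q$ of side at least $1$.
\end{enumerate}
\end{lem}

\begin{proof}
By $TT^*$, \eqref{ker} and Schur's test, $\|Ef(\tau(x),x)\|_{L^2_x}\lesssim\|f\|_2$ for $4$-Lipschitz $\tau$. Now let $\tau$ be bounded and $1$-Lipschitz, and let $t_0<\inf\tau$. Put
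\[
f=e^{it_0\varphi(D)}u(t_0)+E^*(\one_{t_0<t\le\tau(x)}F).
\]
Exhausting this region by bounded lenses shows that $\|f\|_2\lesssim1$. By Duhamel's formula, $(u-Ef)(\tau(x),x)$ is an integral of $K\cdot F$ over the points $(t',x')$ with $t'$ between $\tau(x)$ and $\tau(x')$. There \eqref{ker} applies. Hence $\|u(\tau(x),x)\|_{L^2_x}\lesssim1$, and by truncation this holds for unbounded $\tau$ too.

Let $k\ge0$ be continuous with compact support. Let $a(z)$ be the supremum of $\int k\,dt$ over curves of speed at most $1$ ending at $z$. Then $\p_ta\ge k$, and the sublevel sets of $a$ are bounded by $1$-Lipschitz graphs. Integrating over the levels,
\[
\int k|u|^2\le\int|u|^2\p_ta\le C\sup_\gamma\int k(t,\gamma(t))\,dt .
\]
The space of such curves is locally compact. Apply the Hahn--Banach theorem to the sublinear functional $\Phi\mapsto C\sup\Phi^+$ on its continuous functions of compact support. This gives $\nu$. For free waves use speed $1/4$ throughout.

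For (b), let $\mathcal D(Q)$ be the supremum of the sums $\sum d(F,q)^2$ in the statement. It is superadditive. In a dyadic grid, place at the center of each $Q$ the mass $\mathcal D(Q)-\sum\mathcal D(Q')$, where $Q'$ runs over the children of $Q$. Add the results for finitely many shifted grids, chosen so that any cube lies in a dyadic cube of comparable size. Finally add $|F|^2dz$.
\end{proof}

Add to $\nu$ the lines $x=\text{const}$ through points distributed according to $\pi$. Then average both measures over translations by $y\in\R^3$, with weight $\br y^{-10}$. We call the results the \emph{tempered measures} of $u$, and keep the names $\nu,\pi$. Now $\pi(U)\le\nu[U]$, and $\nu$ dominates $\br\cdot^{-10}*|u|^2$. A translation by $y$ changes each measure by a factor $O(\br y^{10})$. This absorbs the tails of the rapidly decreasing kernels below.

\subsection{Cutoffs}

\begin{lem}\label{mult}
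Multiplication by $\zeta$ is bounded on $Y$ in the following two cases:
\begin{enumerate}
\item[(a)] $\zeta=\zeta(t)$, with $\|\zeta\|_\infty+\|\zeta'\|_{L^1\cap L^2}\lesssim1$;
\item[(b)] $\zeta$ is an average of indicators of lenses, $|\p_t\zeta|\lesssim1$, and $\zeta$ is locally constant outside an $O(1)$-neighborhood of two $1$-Lipschitz graphs.
\end{enumerate}
\end{lem}

\begin{proof}
In both cases $\zeta$ is an integral of indicators of lenses, so $[\zeta Lu]_\infty\lesssim[Lu]_\infty$. Let $F=[L,\zeta]u$. In case (a), $[F]_\infty\lesssim\|F\|_{L^1L^2}+\|F\|_2$ by Minkowski's inequality. In case (b), let $\varrho$ be the distance to the graphs. Lemma \ref{meas}(a) gives both $d(F,q)\lesssim\|\br\varrho F\|_{L^2(q)}$ and, through the trace bound in its proof, $\|\br\varrho F\|_2\lesssim\|u\|_Y$.
\end{proof}

For $R\ge1$ put $\|u\|_{(R)}^2=R^{-1}\|u\|_2^2+R\|Lu\|_2^2$.

\begin{lem}\label{loc}
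We have $\|\cdot\|_Y\lesssim\|\cdot\|_{(R)}$. Let $u\in Y$ have tempered measures $\nu,\pi$. Let $|\p^\alpha\zeta|\lesssim R^{-|\alpha|}$ for $|\alpha|\le3$, and let $U$ be the $CR$-neighborhood of the support of $\zeta$. Assume that each curve of $\nu$ spends a time $O(R)$ in $U$. Then
\[
\zeta u=u^{sm}+u^{osc},\qquad\|u^{sm}\|_{(R)}^2\lesssim\nu[U],\qquad\|u^{osc}\|_Y^2\lesssim\pi(U).
\]
In particular $\|\zeta u\|_Y^2\lesssim\nu[U]$. If $R=1$ we can take $u^{osc}=0$.
\end{lem}

\begin{proof}
\emph{Step 1.} We show that
\begin{equation}\label{star}
\|v\|_Y\lesssim R^{-1/2}\|v\|_2+[Lv]_R .
\end{equation}
Since $[F]_R\lesssim R^{1/2}\|F\|_2$, this includes the first claim. Let $\Omega$ be a lens in a cube $q$ of side greater than $R$, and let $\vartheta$ be $\one_\Omega$ mollified at scale $R$. Then
\[
E^*(\one_\Omega Lv)=E^*((\one_\Omega-\vartheta)Lv)-E^*([L,\vartheta]v).
\]
By the trace bound for free waves, the squared norm of the last term is $\lesssim R^{-1}\int\br{\operatorname{dist}(z,q)/R}^{-10}|v|^2$.

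Split the first term with a partition of unity $\chi_b$, each piece being supported in a lens inside a cube $b$ of side $R$. Only cubes within $O(R)$ of $\p\Omega$ occur. They lie along two Lipschitz graphs, so the pieces are almost orthogonal by \eqref{ker}.

On a cube of side at most $R$, a function smooth at scale $R$ is an integral, of bounded mass, of indicators of the lenses $\{t>a_0,\ t+x_1>a_1,\ t+x_2>a_2\}$. Multiplying by it therefore increases $d(\cdot,b)$ by at most a constant factor. The first term thus has squared norm $\lesssim\sum_b(d(Lv,b)^2+\|Lv\|_{L^2(b)}^2)$.

These bounds can be summed over disjoint cubes $q$, whose $O(R)$-neighborhoods have bounded overlap. The same argument with $\Omega=\{t\le t_0\}$ bounds $\|v(t_0)\|_2$. This proves \eqref{star}.

\emph{Step 2.} Let $F=Lu$ and
\[
F_r(t)=\int_{t-r}^te^{-i(t-t')\varphi(D)}F(t')\,dt',\qquad v=\frac1R\int_0^RF_r\,dr .
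\]
Then $Lv=F-F_R/R$. To bound $F_r(t)$ on a disc of radius $R$, restrict $F$ to a lens of diameter $O(R)$. By \eqref{ker}, the rest of the slab contributes only a tail. Hence $\int_b(|v|^2+|F_R|^2)\lesssim R\,\pi(Cb)$ for cubes $b$ of side $R$.

Set $u^{osc}=\zeta v$ and $u^{sm}=\zeta(u-v)$. The commutator $[L,\zeta]$ has size $1/R$. Also $[\zeta F]_R^2\lesssim\pi(U)$, by Step 1 and Lemma \ref{meas}(b). So \eqref{star} bounds $u^{osc}$. For $u^{sm}$, use $L(u-v)=F_R/R$ and the bound $O(R\,\nu[U])$ for the integral of $|u|^2$ near the support of $\zeta$. If $R=1$, then $\|\zeta u\|_{(1)}^2\lesssim\nu[U]$ directly.
\end{proof}

\subsection{Duality}
Consider finitely many disjoint sets $\Omega_k$, each being the region between two $2$-Lipschitz graphs. Call the family \emph{admissible} if there are numbers $r_k\ge1$ such that $\Omega_k$ lies in a time slab of height $r_k$, and every ball of radius $r$ meets $O(1)$ of the sets with $r_k\ge r$. Lenses in disjoint cubes of side at least $1$ are admissible, and so are disjoint slabs of height at least $1$. An \emph{atom} is a function
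\[
G=G_0+\sum_k\one_{\Omega_k}Ef_k,\qquad\|G\|^2=\|G_0\|_2^2+\sum\|f_k\|_2^2 ,
\]
with an admissible family. Let $\Delta_k(y)$ be the symmetric difference of $\Omega_k$ and $\Omega_k+y$. A point lies in at most two of these sets, and a curve of speed at most $1/4$ spends a time $O(\br y)$ in each. By Lemma \ref{meas}(a),
\begin{equation}\label{diff}
\Big\|\sum_k\one_{\Delta_k(y)}|Ef_k(\cdot-y)|\Big\|_2^2\lesssim\br y\sum\|f_k\|_2^2 .
\end{equation}

\begin{lem}\label{pair}
Let $\Pi$ be a space-time multiplier with symbol in a bounded subset of $C_c^\infty$. For atoms, $\|L\Pi G\|_2\lesssim\|G\|$ and $|\int\br{L\Pi G,G'}dt|\lesssim\|G\|\|G'\|$.
\end{lem}

\begin{proof}
The operator $L\Pi$ has a Schwartz kernel $k_0$ and annihilates free waves, and so does its adjoint. Hence
\[
|L\Pi(\one_{\Omega_k}Ef_k)(z)|\le\int|k_0(y)|\,\one_{\Delta_k(y)}(z)\,|Ef_k(z-y)|\,dy .
\]
With \eqref{diff}, this gives the first bound, and also handles $G_0$ and $G_0'$.

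By symmetry, it remains to sum over the pairs $(\Omega_k,\Omega_l')$ with $r_k\ge r_l'$. The part of a curve inside $\Omega_l'$ has diameter $O(r_l')$. So it meets $O(\br y^3)$ of the sets $\Delta_k(y)$ with $r_k\ge r'_l$, and
\[
\sum_{k:\,r_k\ge r_l'}\int_{\Delta_k(y)\cap\Omega_l'}|Ef_l'|^2\lesssim\br y^4\|f_l'\|_2^2 .
\]
Conclude by \eqref{diff} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
(a) The Hessian of $\omega$ is nondegenerate, so free waves obey the stated Strichartz estimates. They transfer to $V^2$, since $V^2\subset U^p$ for $p>2$ \cite{KT,HHK}. The bound on $\cL\Theta_{\lambda,\mu}u_\lambda$ is part of the norms $Y_B$. Summing it over the modulations above $1/T$ bounds $(1-\Theta_{\lambda,\mu})u_\lambda$.

(b) This is Lemma \ref{meas}(a). For $u_\lambda$ itself take $\mu=\lambda$, and note that $(1-\Theta_{\lambda,\lambda})p_B(D)u_\lambda$ is bounded in $\|\cdot\|_{(1)}$.

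(c) A \emph{test function} of scale $\mu$ is $\cG=\sum_B\Theta_{\lambda,\mu}p_B(D)G_B$, where $G_B$ is an atom in $B$-coordinates and $\sum\|G_B\|^2\le1$. Dualizing the definitions gives, for any $t_0$,
\begin{equation}\label{dual}
\|u\|_{W_\lambda}\lesssim\|u_\lambda(t_0)\|_2+\lambda^{-3/4}\|\cL u_\lambda\|_2+\sup_{\cG}\Big|\int\br{\cL u_\lambda,\cG}\,dt\Big| .
\end{equation}
For the $V^2$ norm of $\Theta_{\lambda,\lambda}u_\lambda$, use slabs, placing the short ones in $G_0$. For the remaining part $v=(1-\Theta_{\lambda,\lambda})u_\lambda$, the squared $V^2$ norm is $\lesssim\|v\|_2\|\cL v\|_2$.

It thus suffices to bound test functions in $W_\lambda$. Apply \eqref{dual} to them, with $t_0\to-\infty$. The $L^2$ term is bounded by Lemma \ref{pair}. We are left with $\int\br{\cL P_\lambda\cG,\cG'}dt$, for test functions of scales $\mu\le\mu'$.

Fix a disc $B'$ of scale $\mu'$. For the discs $B$ of scale $\mu$ meeting it, let $\tilde p_B$ be translates of one bump, equal to $1$ on $B$ and supported in $2B$. By Lemma \ref{pair} in $B$-coordinates, it is enough to show that $\tilde p_B(D)G'_{B'}$ is an atom in those coordinates, with
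\[
\sum_B\|\tilde p_B(D)G'_{B'}\|^2\lesssim\|G'_{B'}\|^2 .
\]

Let $\varrho=\mu'/\mu$. Passing from $B'$- to $B$-coordinates divides times, and squared space-time $L^2$ norms, by $\varrho^2$. This handles $G_0'$. For the commutators, Bessel's inequality in $B$ and \eqref{diff} give, in $B'$-coordinates,
\[
\sum_B\Big\|\sum_k[\tilde p_B(D),\one_{\Omega_k}]Ef_k\Big\|_2^2\lesssim\int_{\R^2}\varrho^{-2}\br{y/\varrho}^{-10}\br y\,dy\,\sum\|f_k\|_2^2\lesssim\varrho\sum\|f_k\|_2^2 .
\]
So they can be placed in the $L^2$ part too.

There remains $\sum_k\one_{\Omega_k}E\tilde p_B(D)f_k$. The terms with $r_k<\varrho^2$ again go into the $L^2$ part. The other sets are admissible in $B$-coordinates, with heights $r_k/\varrho^2$. Indeed, speeds at most $1/2$ in $B$-coordinates are less than $1$ in $B'$-coordinates, and a ball of radius $r$ in the former lies in a ball of radius $O(\varrho^2r)$ in the latter. Orthogonality in $B$ finishes the proof.
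\end{proof}

\begin{lem}\label{time}
Let $\zeta(t)$ be the indicator of an interval, mollified at scale $\lambda^{-3/2}$. Multiplication by $\zeta$ is bounded on $W_\lambda$.
\end{lem}

\begin{proof}
This is clear for the first two terms of the norm. For the third, fix $\mu$, and let $\tilde\zeta$ be $\zeta$ mollified at the time scale $T$ of $\mu$. By Lemma \ref{mult}(a), $\tilde\zeta\Pi_Bu$ is bounded in $Y_B$. In $B$-coordinates, put $v_B=\Pi_B(\zeta u)-\tilde\zeta\Pi_Bu$. The operators $\Theta_{\lambda,\mu}$ and $L\Theta_{\lambda,\mu}$ act on the profile by convolution in time with Schwartz functions. So $v_B$ and $Lv_B$ decay rapidly away from the two endpoints, and $\sum_B\|v_B\|_{(1)}^2\lesssim\|u_\lambda\|_{L^\infty L^2}^2$. Apply Lemma \ref{loc}.
\end{proof}

\section{Properties of the Dirichlet--Neumann operator}\label{sdn}

We prove Proposition \ref{ham}. The area is a power series in $\nabla h=\nabla\Lambda^{-1}\operatorname{Re}w$, so only the kinetic energy needs an argument.

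\emph{Step 1: expansion.} Flatten the domain by $(x,y)\mapsto(x,y+\tilde h)$, where $\tilde h=e^{y\Lambda}h$ and $y<0$. The Dirichlet integral becomes $\int(1+\mathsf M)\nabla\phi\cdot\nabla\phi$. Here $\mathsf M$ is a symmetric matrix, analytic in $\nabla_{x,y}\tilde h$ and vanishing at $0$. Let $\phi_0=e^{y\Lambda}\psi$, and let $\mathsf P$ be the orthogonal projection onto gradients of functions vanishing at $y=0$. The minimizer satisfies $\nabla\phi=\nabla\phi_0-\mathsf{PM}\nabla\phi$. Therefore
\[
\int\psi\,G(h)\psi\,dx=\|\nabla\phi_0\|_2^2+\sum_{k\ge0}(-1)^k\int\mathsf M(\mathsf{PM})^k\nabla\phi_0\cdot\nabla\phi_0\,dx\,dy .
\]
Expanding $\mathsf M$ into monomials gives at most $C^n$ chains of degree $n$, with coefficients at most $C^n$. Polarize each chain, and insert the inputs $f_j$.

\emph{Step 2: the elementary operators.} An input of frequency $\mu$ enters $\nabla\tilde h$ through a kernel $O(e^{c'\mu y}\mu^2\br{\mu x}^{-N})$, for some $c'>0$. It enters $\nabla\phi_0$ through $\mu^{1/2}$ times such a kernel. The Green function of the half-space is $(e^{-|\xi||y-y'|}-e^{|\xi|(y+y')})/(2|\xi|)$. Hence $\mathsf P=\mathsf P_0+\mathsf P_1$, where $\mathsf P_0$ is the projection on the vertical component, and $\mathsf P_1P_\sigma$ has kernel $O(\sigma^3e^{-c'\sigma|y-y'|}\br{\sigma(x-x')}^{-N})$.

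\emph{Step 3: induction along a chain.} An \emph{expression} is an integral of products of translates of the inputs, multiplied by functions of $y$ in the unit ball of $L^2(\R_-)$. Its \emph{cost} is the mass of the integral. It has type $A(\sigma)$ if its spectrum lies in $\sigma/2\le|\xi|\le2\sigma$. It has type $B(\mu)$ if its spectrum lies in $|\xi|\le100\mu$ and the functions of $y$ carry an extra factor $e^{c'\mu y}$. The function $\nabla\phi_0$ has type $A$ and cost $O(1)$.

Multiply by a monomial of degree $d$ whose input frequencies have sum $\mu'$. This multiplies the cost by $C^d$. Type $B(\mu)$ becomes $B(\mu+\mu')$. Type $A(\sigma)$ becomes $B(\mu')$ if $\sigma\le10\mu'$, and a sum of $O(1)$ expressions of type $A$ otherwise.

The operator $\mathsf P_0$ preserves both types, and $\mathsf P_1$ preserves type $A$, up to a bounded factor in the cost. On type $B(\mu)$, $\mathsf P_1P_\sigma$ gives type $A(\sigma)$ and a factor $O((\sigma/\mu)^{1/2})$, by the Cauchy--Schwarz inequality in $y'$. These factors are summable over $\sigma\lesssim\mu$. The whole chain therefore costs $C^n$. Symmetrization is an average, so it keeps this bound.

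\emph{Step 4: the moment bound.} Cut the chain at the two inputs of frequency $\lambda$. The two outer parts are expressions as in Step 3. Between the two inputs all intermediate frequencies are $\sim\lambda$, so each $\mathsf P$ there can be localized to that frequency. Then $y_1-y_2$ is a sum of at most $n+2$ translations, whose kernels decay rapidly at scale $1/\lambda$. This gives the moment bound. \qed

\section{Tools from multilinear harmonic analysis}\label{slw}

\subsection{Slowly modulated waves}
The following is a form of the nonlinear Loomis--Whitney inequality \cite{BCW,BHT,KS}. By density, it also gives a meaning to the integrals in Theorem \ref{LW}.

\begin{lem}\label{smooth}
In the setting of Theorem \ref{LW}, $|\int e^{i\sigma\cdot z}U_1U_2U_3|\lesssim\prod\|u_j\|_{(R)}$.
\end{lem}

\begin{proof}
We have $\widehat U_j=\varpi_j^{1/2}f_j$, with $\|f_j\|_2\sim\|u_j\|_{(R)}$, $\varpi_j=R/(1+R^2p_j^2)$ and $\nabla p_j=\mathbf e_j+O(\delta)$. We absorb $\sigma$ by translating $p_3$. It suffices to bound $\int\varpi_3(-\cdot)|\widehat U_1*\widehat U_2|^2$. Expand the square as an integral over $\alpha+\beta=\alpha'+\beta'$, and use
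\[
|\widehat U_1(\alpha)\widehat U_2(\beta)\widehat U_1(\alpha')\widehat U_2(\beta')|\le|f_1(\alpha)f_2(\beta')|^2\varpi_1(\alpha')\varpi_2(\beta)+|f_1(\alpha')f_2(\beta)|^2\varpi_1(\alpha)\varpi_2(\beta').
\]
The two terms are symmetric. For fixed $\alpha,\beta'$,
\[
\int\varpi_1(\alpha+\beta-\beta')\,\varpi_2(\beta)\,\varpi_3(-\alpha-\beta)\,d\beta\lesssim1,
\]
because the three functions $p_j$ in it are bi-Lipschitz coordinates for $\beta$.
\end{proof}

\subsection{Separating curves}

\begin{lem}\label{whit}
Let $\nu_j$, $j=1,2,3$, be probability measures on curves in $\R^3$ with tangent $\mathbf e_j+O(\delta)$. Fix $C_0$ and put $m_j(Q)=\nu_j[C_0Q]$. For every large $M$ there is a Whitney family such that, for $i\ne j$,
\[
\sum_{\ell_Q>1}m_i(Q)m_j(Q)\le\frac CM,\qquad\sum_Q\big(m_1m_2m_3\big)^{1/2}(Q)\le C_M .
\]
The constants $c_2$ and $C$ depend only on $C_0$.
\end{lem}

\begin{proof}
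\emph{Step 1: pairs of curves.} Let $\mathbb P=\nu_1\otimes\nu_2$. For a pair $p=(\gamma_1,\gamma_2)$, exactly one line parallel to $\mathbf e_3$ meets both curves. Let $z(p)$ be its point on $\gamma_1$, and let $d(p)$ be $1$ plus the distance between the two points. Define
\[
D(z,r)^2=\mathbb P\{|z(p)-z|+d(p)\le r\},\qquad I(z,r)=\mathbb P\{r/2\le d(p)\le4r,\ |z(p)-z|\le10r\}.
\]
By transversality, for a ball $b$ of center $z$ and radius $r$, we have $D(z,r)^2\le\nu_1[b]\nu_2[b]$. If $r\ge1$, we also have $\nu_1[b]\nu_2[b]\le D(z,Cr)^2$.

Say that $z,z'$ are \emph{stacked at scale} $r\in2^{\mathbb N}$ if their third coordinates differ by a number in $[r,2r)$, and their other coordinates differ by at most $r$. Let $b,b'$ be the balls of radius $r/100$ around them. A pair with one curve meeting $b$ and the other meeting $b'$ is counted in $I(z,r)$. Regrouping the four masses, we get
\begin{equation}\label{link}
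D(z,r/100)\,D(z',r/100)\le\big(\nu_1[b]\nu_2[b']\big)^{1/2}\big(\nu_1[b']\nu_2[b]\big)^{1/2}\le I(z,r).
\end{equation}

\emph{Step 2: the stopping rule.} For $r_0\ge1$ let
\[
\Phi(z,r_0)=\sum_{r\ge r_0\text{ dyadic}}\frac{I(z,r)}{D(z,r/100)^2},
\]
with the value $\infty$ if a denominator vanishes. Split $\R^3$ into cubes $q$ of diameter $r/200$. On $q$, the denominator is at least $\mathbb P\{z(p)\in q,\ d(p)\le r/200\}$. Hence
\[
\int\Phi(z(p),200\,d(p))\,d\mathbb P\le\sum_r\sum_q\sup_qI(\cdot,r)\lesssim1 .
\]
Call $(z,r_0)$ \emph{active} if $\Phi(z,r_0)\le M$. Then $(z(p),200\,d(p))$ is active for all pairs outside a set of measure $O(1/M)$.

Let $r_{12}(z)=\inf(r_0+|z-z'|)$, over active $(z',r_0)$. Define $r_{13}$ and $r_{23}$ in the same way, and take a Whitney family for the minimum of the three functions.

A pair counted in $m_1m_2(Q)$ satisfies $|z(p)-z_Q|+d(p)\lesssim C_0\ell_Q$. So each pair is counted $O(1)$ times, and $\sum m_1m_2\lesssim1$. If $\ell_Q>1$, then $\ell_Q\le c_2r_{12}(z_Q)$. For $c_2$ small, such a pair must then lie in the exceptional set. This proves the first bound.

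\emph{Step 3: reduction to one curve.} By symmetry we may sum only over the cubes where the minimum at $z_Q$ is $r_{12}$. Let $D_Q^2=m_1m_2(Q)$. Let $I_Q$ be the measure of the pairs with $\ell_Q/C'\le d(p)\le C'\ell_Q$ and $|z(p)-z_Q|\le C'\ell_Q$, for a large constant $C'$. Then $\sum(D_Q^2+I_Q)\lesssim1$. By the Cauchy--Schwarz inequality, it suffices to show that
\begin{equation}\label{chain}
\sum_Q\frac{D_Q^2}{D_Q^2+I_Q}\le C_M
\end{equation}
for any finite set of these cubes, with $D_Q>0$, whose dilates $C_0Q$ all meet one curve of $\nu_3$.

Fix $A\gg1/c_2$. Select a smallest remaining cube $Q_i$. Assign to it, and remove, all remaining cubes $Q$ with $|z_Q-z_{Q_i}|\le A\ell_Q$. Repeat until no cube is left. Choose active $(z_i,r_i)$ with $r_i+|z_i-z_{Q_i}|\le2\ell_{Q_i}/c_2$.

\emph{Step 4: few cubes are selected.} Two selected cubes are far apart compared with their sizes, and both lie close to the same curve. So $z_i$ and $z_j$ are stacked at a scale $r\ge\max(r_i,r_j)$. By \eqref{link}, the terms of index $r$ in $\Phi(z_i,r_i)$ and $\Phi(z_j,r_j)$ have product at least $1$. Each is at most $M$, so each is at least $1/M$. Thus every $z_i$ sees the others at no more than $M^2$ scales.

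A finite subset of $\R$ in which every point sees at most $n$ dyadic scales has at most $8^n$ points. Indeed, cut its convex hull into eight equal intervals; within each interval, every point loses a scale. So at most $8^{M^2}$ cubes are selected.

\emph{Step 5: the cubes assigned to $Q_i$.} Only $O(1)$ of them have $|z_Q-z_{Q_i}|\le A\ell_{Q_i}$. For any other, $z_Q$ and $z_i$ are stacked at a scale $r\ge r_i$, with
\[
r/A\lesssim\ell_Q\lesssim(c_2+1/A)\,r .
\]
There are $O(1)$ such cubes for each $r$. They satisfy $D_Q\le D(z_Q,r/100)$ and, if $C'$ is large, $I(z_i,r)\le I_Q$. By \eqref{link},
\[
\frac{D_Q^2}{I_Q}\le\frac{I(z_i,r)}{D(z_i,r/100)^2}.
\]
The sum over $r$ is at most $M$. This proves \eqref{chain}.
\end{proof}

\subsection{Proof of Theorem \ref{LW}}
Let $\mathcal A$ be the best constant in the theorem among cubes of side at most $R_0$. It is finite, by Lemmas \ref{smooth} and \ref{loc} on unit cubes.

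Let $\|u_j\|_Y=1$, and transport the tempered measures $\nu_j,\pi_j$ by $A_j$. The curves of $\nu_j$ have tangent $\mathbf e_j+O(\delta)$. Take the Whitney family of Lemma \ref{whit} for the normalized measures. For each $Q$, apply Lemma \ref{loc} with $R=\ell_Q$ to the pullback of a bump equal to $1$ on $Q$. If $C_0$ is a large absolute constant, then on $Q$
\[
u_j=u_j^{sm}+u_j^{osc},\qquad\|u_j^{sm}\|_{(\ell_Q)}^2\lesssim m_j(Q),\qquad\|u_j^{osc}\|_Y^2\lesssim\pi_j(C_0Q)\lesssim m_j(Q),
\]
and $u_j^{osc}=0$ if $\ell_Q=1$.

Up to a constant, $\chi\chi_Q$ is a cutoff of the kind allowed in the definition of $\mathcal A$, and its Fourier transform is bounded in $L^1$. Estimate the product of the three smooth parts by Lemma \ref{smooth}, and all other products by the definition of $\mathcal A$. This gives
\[
\Big|\int\chi e^{i\sigma\cdot z}U_1U_2U_3\Big|\lesssim\sum_Q(m_1m_2m_3)^{1/2}+\mathcal A\sum_{\{i,j,k\}=\{1,2,3\}}\ \sum_{\ell_Q>1}\pi_k(C_0Q)^{1/2}(m_im_j)^{1/2}.
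\]
Since $\sum_Q\pi_k(C_0Q)\lesssim1$, Lemma \ref{whit} yields
\[
\mathcal A\le C_M+CM^{-1/2}\mathcal A,
\]
with $C$ independent of $M$. Taking $M$ large bounds $\mathcal A$ independently of $R_0$. \qed

\begin{thebibliography}{99}
\bibitem{BBC} I. Bejenaru, V. Borges, T. Chan, \emph{Transference theory for the trilinear restriction estimate and an application to the quadratic NLS in 3D}, arXiv:2610.22237.
\bibitem{BHT} I. Bejenaru, S. Herr, D. Tataru, \emph{A convolution estimate for two-dimensional hypersurfaces}, arXiv:0809.5091.
\bibitem{BCW} J. Bennett, A. Carbery, J. Wright, \emph{A non-linear generalisation of the Loomis--Whitney inequality and applications}, Math. Res. Lett. 12 (2005).
\bibitem{CS} W. Craig, C. Sulem, \emph{Numerical simulation of gravity waves}, J. Comput. Phys. 108 (1993).
\bibitem{DIPP} Y. Deng, A. Ionescu, B. Pausader, F. Pusateri, \emph{Global solutions of the gravity-capillary water-wave system in three dimensions}, Acta Math. 219 (2017).
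\bibitem{D} S. Doi, \emph{Remarks on the Cauchy problem for Schr\"odinger-type equations}, Comm. Partial Differential Equations 21 (1996).
\bibitem{GMS} P. Germain, N. Masmoudi, J. Shatah, \emph{Global existence for capillary water waves}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{GMS2} P. Germain, N. Masmoudi, J. Shatah, \emph{Global solutions for the gravity water waves equation in dimension 3}, Ann. of Math. 175 (2012).
\bibitem{G} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, arXiv:1409.4683.
\bibitem{HHK} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{IPT} M. Ifrim, B. Pineau, D. Tataru, \emph{Rough global solutions for 3D gravity waves with nonlocalized data}, arXiv:2611.36584.
\bibitem{IT} M. Ifrim, D. Tataru, \emph{Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions}, arXiv:2404.09970.
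\bibitem{KS} H. Koch, S. Steinerberger, \emph{Convolution estimates for singular measures and some global nonlinear Brascamp--Lieb inequalities}, arXiv:1404.4536.
\bibitem{KT} H. Koch, D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{Wang} X. Wang, \emph{Global regularity for the 3D finite depth capillary water waves}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{Wu} S. Wu, \emph{Global wellposedness of the 3-D full water wave problem}, Invent. Math. 184 (2011).
\bibitem{Z} V. Zakharov, \emph{Stability of periodic waves of finite amplitude on the surface of a deep fluid}, J. Appl. Mech. Tech. Phys. 9 (1968).
\bibitem{Zheng} F. Zheng, \emph{Long-term regularity of 3D gravity water waves}, arXiv:1910.01912.
\end{thebibliography}

\end{document}
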